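\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\codim}{codim}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{DVC}{DCC Volumes Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The set of volumes of non-log-canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

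\begin{abstract}
A pair $(X,B)$ of dimension $n$ which is log canonical outside a point has a local volume $V(X,B)\in\Q_{\geq0}$. For surfaces this is Wahl's invariant $-P\cdot P$. The main theorem (\ref{dcc}) is that these volumes satisfy the DCC when the coefficients of $B$ lie in a DCC set and $X$ has a klt complement of fixed index, for instance when $X$ is Gorenstein canonical. This extends Wahl's DCC Volumes Conjecture on rational double points to every dimension, and proves it. We also show (\ref{bounded}) that fixing a positive volume bounds the Cartier index of $K_X+B$ and the multiplicity and embedding dimension of $X$. Both results come from an integral formula (\ref{formula}) for the volume, and a comparison theorem (\ref{compare}) for the functions appearing in it.
\end{abstract}
\maketitle

\section{Introduction}

By the theorem of J\o rgensen and Thurston, the volumes of hyperbolic $3$-manifolds form a well-ordered set, and each value is taken finitely often. Wahl \cite{W1} attached to a normal surface singularity a volume $-P\cdot P$, which multiplies by the degree in coverings of the link and vanishes exactly in the log canonical case. Boucksom, de Fernex and Favre \cite{BFF} extended the definition to isolated singularities of any dimension. For Gorenstein singularities, the set of values is known to behave as in hyperbolic geometry.

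\begin{theorem}[\cite{G}, \cite{Z}]
The volumes of Gorenstein surface singularities satisfy the DCC, with least non-zero value $1/42$. In each dimension, the non-zero volumes of isolated Gorenstein singularities are bounded away from $0$.
\end{theorem}

Zhang's proof writes the volume as $\sum a_iv_i$, a sum over the exceptional divisors of the log canonical modification. The $a_i$ are positive integers. The $v_i$ are volumes of projective log canonical pairs, and so lie in a DCC set by the theorem of Hacon, McKernan and Xu \cite{HMX2}.

In \cite{W2}, Wahl introduced the volume of a surface pair, and in particular of an orbifold pair. He showed that the DCC fails for orbifold pairs on Gorenstein surfaces, and proposed the following replacement, which he proved for star-shaped resolution graphs.

\begin{DVC}[\cite{W2}]
On rational double points, the volumes of orbifold pairs satisfy the DCC, and the least non-zero one is $1/3528$.
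\end{DVC}

For pairs the formula $\sum a_iv_i$ no longer suffices. Each $a_i$ is a multiplicity of the boundary minus a log discrepancy, and its denominator is unbounded already on the singularities $A_k$ (Example \ref{Ak}). In higher dimension there is also no classification of graphs to fall back on.

The purpose of this paper is to prove the DCC in all dimensions, together with a finiteness theorem for each value. Let $(X,x)$ be a normal germ of dimension $n\geq2$, and let $(X,B)$ be a pair which is log canonical outside $x$. If $f:Y\to X$ is the log canonical modification, with reduced exceptional divisor $E$, we put
$$V(X,B)=-\bigl(K_Y+E+B_Y-f^*(K_X+B)\bigr)^n.$$
A \emph{klt $r$-complement} of $X$ is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $r(K_X+\Delta)$ is Cartier near $x$. If $X$ is Gorenstein canonical, one can take $r=1$ and $\Delta=0$. No relation between $\Delta$ and $B$ is assumed.

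\begin{theorem*}[\ref{dcc}]
Fix $n$, $r$, and a DCC set $I\subset[0,1]\cap\Q$. Consider the $n$-dimensional pairs $(X,B)$, log canonical outside $x$, for which $B$ has coefficients in $I$ and $X$ has a klt $r$-complement. Their volumes $V(X,B)$ satisfy the DCC. In particular, the non-zero ones have a positive minimum.
\end{theorem*}

According to a recent preprint \cite{OA}, every $\epsilon$-log canonical germ has a klt $r$-complement with $r=r(n,\epsilon)$. With that result, the theorem applies to all $\epsilon$-log canonical $X$ (Corollary \ref{eps}). Nothing else in this paper depends on \cite{OA}. The DCC is false for the class of all klt germs, and for the class of Gorenstein log canonical germs (Example \ref{sharp}).

The second main result is a local counterpart of the boundedness of stable pairs of fixed volume \cite{HMX3}.

\begin{theorem*}[\ref{bounded}]
Fix in addition $v>0$. There is an integer $m$ such that, for every pair as above with $V(X,B)=v$:
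\begin{enumerate}
\item $m(K_X+B)$ is Cartier.
\item $Y$ is the normalized blow-up of an $\mathfrak m_x$-primary ideal of multiplicity $m^nv$.
\item $X$ has multiplicity at most $m^nv$, and embedding dimension at most $m^nv+n-1$.
\end{enumerate}
\end{theorem*}

Statements (2) and (3) also hold for isolated Gorenstein singularities of fixed positive volume (Corollary \ref{gor}). For klt singularities there are boundedness theorems involving a different invariant, the normalized volume; see \cite{XZ}.

The proofs replace the numbers $a_i$ by the log discrepancies of $(X,\Delta)$, which are positive multiples of $1/r$. To do so we join $\Delta$ to $B$ by the segment $B_t=(1-t)\Delta+tB$. For a divisor $F$ over $x$, let $v_F(t)$ be the volume of the pair induced on $F$ by the log canonical modification of $(X,B_t)$, or $0$ if $F$ does not appear there.

\begin{theorem*}[\ref{formula}]
$\displaystyle V(X,B)=n\sum_F A_{X,\Delta}(F)\int_0^1 v_F(t)\,\frac{dt}{t^{n+1}}.$
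\end{theorem*}

For each fixed $t$, the numbers $v_F(t)$ satisfy the DCC by \cite{HMX2}. This does not control the integrals. What is needed is a statement for all $t$ at once, although the models change with $t$ and $B_t$ is not monotone in $t$.

\begin{theorem*}[\ref{compare}]
Every uniformly bounded sequence of functions $v_F$, with $n,r,I$ fixed, has a pointwise non-decreasing subsequence.
\end{theorem*}

The reduction of this theorem to monomial valuations on a fixed log smooth family follows the strategy of \cite[\S5]{HMX1}. The additional ingredients are a convexity property, which encodes the whole function $v_F$ in one finite set of lattice data, and a chain condition for such sets of the type found by Maclagan \cite{M}.

Section 2 collects the results we quote. The formula is proved in Section 3, and the comparison theorem in Sections 4 and 5. The main theorems are in Sections 6 and 7. Section 8 treats orbifold pairs, where a short computation supplies the constant $1/3528$. Our constants are not effective for $n\geq3$. They must be at least doubly exponential in $n$ (Example \ref{sylvester}).

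\section{Review of adjunction and boundedness theorems}

We work with varieties over $\C$ and use the terminology of \cite{KM}; ``lc'' means log canonical, and $\N$ includes $0$. The log discrepancy of a divisor $F$ with respect to $(X,B)$ is written $A_{X,B}(F)$. For $I\subset\R_{\geq0}$, let $I_+$ be the set of finite sums of elements of $I$, including $0$. If $I$ satisfies the DCC, then so does $I_+$, and a given number is a sum of non-zero elements of $I$ in only finitely many ways.

\begin{proposition}[{\cite[16.6--16.7]{FA}, \cite[\S\S3.3, 4.1]{K}}]\label{adj}
Let $(Y,E+\sum b_jC_j)$ be lc, with $E$ reduced and all $b_j>0$. Let $S$ be the normalization of a component of $E$, and write $(K_Y+E+\sum b_jC_j)|_S=K_S+D$, where $D$ is the different. Then $(S,D)$ is lc. For a prime divisor $\Gamma\subset S$, one of the following holds.
\begin{enumerate}
\item No $C_j$ contains the image of $\Gamma$, and $\Gamma$ has coefficient $1$ in $D$.
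\item At the generic point of the image of $\Gamma$, $Y$ has a cyclic quotient singularity of order $m\geq1$, and $\Gamma$ has coefficient $1-(1-\sum n_jb_j)/m$. Here $n_j\in\N$ is positive exactly when $C_j$ contains the image of $\Gamma$.
\end{enumerate}
The case which occurs, and the integers $m,n_j$, do not depend on the $b_j$.
\end{proposition}

\begin{theorem}[Hacon--McKernan--Xu]\label{hmx}
Fix a dimension and a DCC set $\Lambda\subset[0,1]$ of real numbers.
\begin{enumerate}
\item \cite[1.1]{HMX2} The lc thresholds of $\R$-Cartier divisors with respect to lc pairs, all coefficients being in $\Lambda$, satisfy the ACC.
\item \cite[1.3]{HMX2} The volumes $\vol(K_S+D)$ of projective lc pairs with coefficients in $\Lambda$ satisfy the DCC.
\item \cite[1.3]{HMX2}, \cite[3.1]{HMX1} The pairs in (2) with $0<\vol(K_S+D)\leq v$ are log birationally bounded. That is, each $S$ has a birational map $Z\dashrightarrow S$ from a member $(Z,\Sigma)$ of a bounded family, where the reduced divisor $\Sigma$ contains the exceptional divisors and the strict transform of the support of $D$.
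\item \cite[1.8]{HMX1} If an lc pair $(\mathcal Z,\Psi)$ with rational coefficients is projective and log smooth over a smooth variety $T$, then $\vol(K_{\mathcal Z_z}+\Psi_z)$ is independent of $z\in T$.
\item \cite[1.1]{HMX3} The projective semi-log canonical pairs $(E,D)$ with rational coefficients in $\Lambda$, and with $K_E+D$ ample of fixed volume, form a bounded family. In particular, their coefficients lie in a finite set, and the Cartier index of $K_E+D$ is bounded.
\end{enumerate}
\end{theorem}

The next two lemmas are well-known consequences of \cite{HMX2} and \cite{B}.

\begin{lemma}\label{gap}
Given $d$ and a DCC set $\Lambda\subset[0,1]$, there is $\theta<1$ with the following property. If $(Z,\Xi)$ is a projective log smooth pair of dimension at most $d$, with coefficients in $\Lambda$ and $K_Z+\Xi$ big, then $K_Z+\theta\Xi$ is big.
\end{lemma}
\begin{proof}
Otherwise, continuity of the volume gives pairs $(Z_k,\Xi_k)$ and an increasing sequence $\theta_k<1$ with $0<\vol(K_{Z_k}+\theta_k\Xi_k)<1/k$. Since $\bigcup\theta_k\Lambda$ satisfies the DCC, this contradicts Theorem \ref{hmx}(2).
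\end{proof}

\begin{lemma}\label{index}
Given $n$ and a finite set of rational coefficients, there is $m$ with the following property. Let $(Y,\Theta)$ be an lc pair of dimension $n$ with these coefficients, and suppose $Y$ admits a klt boundary. Then $m(K_Y+\Theta)$ is Cartier at the generic point of every lc center.
\end{lemma}
\begin{proof}
Apply Birkar's theorem on complements \cite[1.8]{B} to the identity map of $Y$, at a general closed point of the center. Near that point it gives $\Theta^+\geq\Theta$ with $(Y,\Theta^+)$ lc and $m(K_Y+\Theta^+)$ Cartier, for a bounded $m$. The effective $\Q$-Cartier divisor $\Theta^+-\Theta$ cannot contain an lc center of $(Y,\Theta)$.
\end{proof}

Two further results are used only in Section 7.

\begin{theorem}[{\cite[7.20]{K}}]\label{depth}
Let $(Y,\Theta)$ be lc, and let $G$ be an integral divisor which is locally $\Q$-linearly equivalent to some $\Theta'$ with $0\leq\Theta'\leq\Theta$. If the scheme-theoretic point $y$ is not an lc center, then $\depth_y\cO_Y(-G)\geq\min(3,\codim y)$.
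\end{theorem}

\begin{theorem}[{Koll\'ar; see \cite[2.2.4]{F}}]\label{bpf}
Let $(Y,\Xi)$ be klt of dimension $n$, and $f:Y\to X$ projective. If $M$ is an $f$-nef Cartier divisor and $2M-(K_Y+\Xi)$ is $f$-ample, then $mM$ is $f$-free for some $m$ depending only on $n$.
\end{theorem}

\section{Pairs and their invariant $-P^n$}

Let $X$ be a normal variety of dimension $n\geq2$, which we shrink freely around a closed point $x$. Let $B$ be an effective $\Q$-divisor such that $K_X+B$ is $\Q$-Cartier and $(X,B)$ is lc outside $x$. On a birational model $Y\to X$, we write $E_Y$ for the reduced exceptional divisor and $B_Y$ for the strict transform of $B$.

The \emph{lc modification} $f:Y\to X$ is the projective birational morphism for which $(Y,E_Y+B_Y)$ is lc and $K_Y+E_Y+B_Y$ is $f$-ample \cite{OX}. It is the ample model over $X$ of $K_W+E_W+B_W$, for any log resolution $g:W\to X$, and it is an isomorphism outside $x$. Write
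$$P=K_Y+E_Y+B_Y-f^*(K_X+B)=-\sum a_iE_i.$$
If $(X,B)$ is lc, then $Y=X$ and $P=0$. Otherwise the negativity lemma \cite[3.39]{KM} shows that all $a_i>0$ and that $E_Y=f^{-1}(x)$.

\begin{definition}
The \emph{volume} of $(X,B)$ is $V(X,B)=-P^n=\sum a_i\,(P^{n-1}\cdot E_i)$.
\end{definition}

Thus $V(X,B)\geq0$, with equality if and only if $(X,B)$ is lc. Now choose $W$ with a morphism $p:W\to Y$, and keep the name $P$ for $p^*P$. Since $(Y,E_Y+B_Y)$ is lc, we have
\begin{equation}\label{zar}
K_W+E_W+B_W-g^*(K_X+B)=P+N,
\end{equation}
with $N$ effective and $p$-exceptional.

\begin{lemma}\label{max}
$P$ is the largest $g$-nef divisor which is $\leq P+N$.
\end{lemma}
\begin{proof}
If $Q$ is $g$-nef and $Q\leq P+N$, then $Q-P$ is $p$-nef and $p_*(P-Q)\geq0$. The negativity lemma gives $P\geq Q$.
\end{proof}

For $n=2$, therefore, \eqref{zar} is the Zariski decomposition, and $V(X,B)$ is the invariant $-P_B\cdot P_B$ of \cite{W2}; this description of it is due to Veys (see \cite[\S1]{W2}). In the notation of that paper, $Vol(X,\sum c_iC_i)=V(X,\sum(1-c_i)C_i)$. For an isolated singularity and $B=0$, one recovers the volume of \cite{BFF}, by \cite[3.2]{Z}.

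From now on, fix $n\geq2$, $r\geq1$, and a DCC set $I\subset[0,1]\cap\Q$. We may assume $0,1\in I$.

\begin{definition}
$\cP=\cP(n,r,I)$ is the class of triples $(X,B,\Delta)$, where $(X,B)$ is as above with coefficients in $I$, and $\Delta$ is a klt $r$-complement of $X$.
\end{definition}

For such a triple and real $t\in[0,1]$, put $B_t=(1-t)\Delta+tB$ and $A_t=A_{X,B_t}$. On a model $Y$, put $\Theta_{t,Y}=E_Y+(B_t)_Y$. The coefficients of $\Delta$ lie in $\frac1r\N$, and $A_0$ takes values in $\frac1r\Z_{>0}$. The pair $(X,B_t)$ is klt for small $t$, and klt outside $x$ for $t<1$.

\begin{proposition}\label{chambers}
Each $(X,B_t)$ has an lc modification $Y_t$, and $Y_t$ admits a klt boundary. There are rational numbers $0=t_0<\dots<t_l=1$ such that $Y_t$ is a fixed model $Y$ on each \emph{chamber} $(t_{i-1},t_i)$. On the closure of the chamber, $(Y,\Theta_{t,Y})$ is lc, and there is a morphism $Y\to Y_t$ under which $K_Y+\Theta_{t,Y}$ is the pull-back of $K_{Y_t}+\Theta_{t,Y_t}$.
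\end{proposition}
\begin{proof}
Let $g:W\to X$ be a log resolution of $(X,B+\Delta)$, and write $K_W+\Delta^W=g^*(K_X+\Delta)$. For small rational $\delta>0$, the divisors $(1-\delta)\Theta_{t,W}+\delta\Delta^W$ are klt boundaries for all $t\in[0,1]$. Their adjoint divisors are $\R$-linearly equivalent over $X$ to $(1-\delta)(K_W+\Theta_{t,W})$. As $g$ is birational, every divisor is big over $X$. The assertions now follow from the existence and finiteness of ample models \cite[1.2, 1.1.5]{BCHM} and the base point free theorem.
\end{proof}

Fix a log resolution $W$ of $(X,B+\Delta)$ dominating all the $Y_t$, and let $P_t+N_t$ be the decomposition \eqref{zar} for $B_t$. The sum $P_t+N_t$ is affine in $t$. The divisor $P_t$ is continuous in $t$ and affine on each chamber. For a prime divisor $F\subset W$ mapping to $x$, define
$$v_F(t)=P_t^{n-1}\cdot F.$$
This is a continuous non-negative function on $[0,1]$, which vanishes near $0$. It is positive exactly when $F$ is a divisor on $Y_t$.

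\begin{theorem}\label{formula}
For $0<u\leq1$,
$$V(X,B_u)=n\,u^n\sum_FA_0(F)\int_0^uv_F(t)\,\frac{dt}{t^{n+1}}.$$
\end{theorem}
\begin{proof}
Fix a chamber, with model $Y$. On $Y$ we have $P_t=(1-t)Q_0+tQ_1$, where $Q_j=\sum_{F\subset Y}A_j(F)F$. Both $Q_j$ are $\Q$-Cartier, because $P_t$ is so for all rational $t$ in the chamber. The derivative of $P_t/t$ is $-Q_0/t^2$, so
$$\frac{d}{dt}\,\frac{V(X,B_t)}{t^n}=-\frac d{dt}\Bigl(\frac{P_t}t\Bigr)^n=\frac{n\,P_t^{n-1}\cdot Q_0}{t^{n+1}}=\frac n{t^{n+1}}\sum_FA_0(F)v_F(t).$$
The function $V(X,B_t)=-P_t^n$ is continuous and vanishes near $0$. Now integrate.
\end{proof}

\begin{example}\label{Ak}
Let $X=A_k$ with $k\geq2$, and $\Delta=0$. Let $B$ be the reduced sum of two curves whose transforms on the minimal resolution meet an end curve $F$ transversally at general points. The lc modification extracts only $F$, with $e=-F^2=1+1/k$, and $a=(k-1)/(k+1)$. Here $A_0(F)=1$ and $v_F(t)=\max(2t-e,0)$. The formula gives
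$$V(X,B)=(2-e)^2/e=(k-1)^2/k(k+1),$$
which increases to $1$.
\end{example}

\section{The functions $v_F$ and their intervals}

Suppose $v_F\neq0$, and put $J_F=\{t\in(0,1)\mid v_F(t)>0\}$. For $t\in J_F$, let $S_t$ be the normalization of the image of $F$ in $Y_t$, and let $D_t$ be the different of $(Y_t,\Theta_{t,Y_t})$ on it. Then $(S_t,D_t)$ is a projective lc pair, and $K_{S_t}+D_t$ is ample of volume $v_F(t)$. All the $S_t$ are birational to $F$. For a prime divisor $\Gamma$ over $F$, write $\alpha_t(\Gamma)\geq0$ for its log discrepancy with respect to $(S_t,D_t)$.

\begin{lemma}\label{convex}
$J_F$ is an open interval. On it, $v_F^{1/(n-1)}$ is concave, and each function $\alpha_t(\Gamma)$ is convex.
\end{lemma}
\begin{proof}
Let $t,t'\in J_F$ and $t''=\lambda t+(1-\lambda)t'$, with $0<\lambda<1$. By Lemma \ref{max}, the divisor
$$H=P_{t''}-\lambda P_t-(1-\lambda)P_{t'}=\lambda N_t+(1-\lambda)N_{t'}-N_{t''}$$
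is effective. Neither $N_t$ nor $N_{t'}$ contains $F$. Hence neither $N_{t''}$ nor $H$ contains $F$, and $H|_F$ is effective. The Khovanskii--Teissier inequality for the nef classes $P_t|_F$ and $P_{t'}|_F$ now gives the concavity of $v_F^{1/(n-1)}$. In particular $t''\in J_F$.

By adjunction, the pull-back of $K_{S_t}+D_t$ to $F$ is $K_F+\Phi_t$, where $\Phi_t=(\Theta_{t,W}-F-N_t)|_F$. We have $\Phi_{t''}=\lambda\Phi_t+(1-\lambda)\Phi_{t'}+H|_F$. Taking log discrepancies gives the convexity.
\end{proof}

For $\beta\in I_+$ and $\gamma\in\frac1r\N$, put
$$\ell_{\beta,\gamma}(t)=1-t\beta-(1-t)\gamma.$$

\begin{lemma}\label{support}
Let $C\subset J_F$ be a chamber, and $\Gamma$ a prime divisor on the model $S_t$, $t\in C$. There are $m\geq1$, $\beta\in I_+$ and $\gamma\in\frac1r\N$ such that
$$m\,\alpha_t(\Gamma)\geq\ell_{\beta,\gamma}(t)\quad\text{for all }t\in J_F,$$
with equality for $t\in C$.
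\end{lemma}
\begin{proof}
Equality on $C$ is Proposition \ref{adj}; in case (1) take $m=\beta=\gamma=1$. A convex function lies above any affine function with which it agrees on an open interval.
\end{proof}

For each fixed real $s\in[0,1]$, the set
$$\Lambda_s=\{1-\ell_{\beta,\gamma}(s)/m\mid m\geq1,\ \beta\in I_+,\ \gamma\in\tfrac1r\N\}\cap[0,1]$$
satisfies the DCC.

\begin{proposition}\label{ends}
As $(X,B,\Delta)\in\cP$ and $F$ vary, the lower endpoints of the intervals $J_F$ satisfy the ACC, and the upper endpoints satisfy the DCC.
\end{proposition}
\begin{proof}
Suppose that $\tau_k\in(0,1)$ is a strictly increasing sequence of lower endpoints, or a strictly decreasing sequence of upper endpoints. Let $s$ be its limit. We drop the index $k$ from the geometric data. Let $C\subset J_F$ be the chamber adjacent to $\tau=\tau_k$, and $Y$ its model. In both cases, $s$ lies on the same side of $\tau$ as $C$.

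Let $S$ be the normalization of the image of $F$ in $Y$. Since $v_F(\tau)=0$, the morphism $Y\to Y_\tau$ contracts $F$. Let $G$ be a general fiber of the Stein factorization of $S\to Y_\tau$; it is normal, and $1\leq\dim G\leq n-1$. For all $t\in[0,1]$, adjunction defines divisors $H_t$ by $(K_Y+\Theta_{t,Y})|_G=K_G+H_t$. They are affine in $t$. The divisor $K_G+H_t$ is ample for $t\in C$, and numerically trivial for $t=\tau$. Therefore $K_G+H_s$ is ample.

Put $\theta_k=\min\{\tau/s,(1-\tau)/(1-s)\}$, omitting a ratio whose denominator is $0$. Then $\theta_k<1$ and $\theta_k\to1$. We have $B_\tau\geq\theta_kB_s$, and Proposition \ref{adj} gives $H_\tau\geq\theta_kH_s$.

Since $Y$ admits a klt boundary, it has a small $\Q$-factorialization $Y'$ \cite[1.4.3]{BCHM}. The pair $(Y',\Theta_{\tau,Y'})$ is lc, hence so is $(Y',E_{Y'}+\theta_k(B_s)_{Y'})$. The coefficients of $B_s$ lie in a fixed DCC set. By Theorem \ref{hmx}(1), the pair $(Y,\Theta_{s,Y})$ is lc for large $k$. So $(G,H_s)$ is lc, with coefficients in $\Lambda_s$.

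On a log resolution $G'\to G$, let $\Xi$ be the strict transform of $H_s$ plus the reduced exceptional divisor. Then $K_{G'}+\Xi$ is big. By Lemma \ref{gap}, $K_{G'}+\theta_k\Xi$ is big for large $k$. Push forward to $G$ and add the effective divisor $H_\tau-\theta_kH_s$. We find that $K_G+H_\tau$ is big, which is a contradiction.
\end{proof}

\begin{corollary}\label{length}
Every sequence of intervals $J_F$ has a subsequence which is non-decreasing under inclusion. There is $\lambda=\lambda(n,r,I)>0$ such that always
$$\int_0^1v_F(t)\,dt\geq\frac\lambda n\,\max v_F.$$
\end{corollary}
\begin{proof}
The first statement restates the Proposition. It implies that the lengths of the $J_F$ have a positive lower bound $\lambda$. By concavity, $v_F^{1/(n-1)}$ lies above the tent function on $J_F$ having the same maximum at the same point. The $(n-1)$-st power of that function has integral $|J_F|\max v_F/n$.
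\end{proof}

\section{Comparison of the functions $v_F$}

We first prove a combinatorial lemma. For $\Omega=\N$ it is equivalent to Maclagan's theorem on monomial ideals \cite{M}, and the general case is also standard in the theory of well-quasi-orders.

\begin{lemma}\label{wqo}
Let $\Omega$ be a well-ordered set, and give $\N^p\times\Omega$ the product order. For finite subsets, write $\cC\preceq\cC'$ if every element of $\cC'$ is $\geq$ some element of $\cC$. Then every sequence of finite subsets has a subsequence $\cC_1\preceq\cC_2\preceq\cdots$.
\end{lemma}
\begin{proof}
A partially ordered set is \emph{well partially ordered} if every sequence has terms $u\leq u'$ with $u$ before $u'$. Equivalently, every sequence has a non-decreasing subsequence.

We claim that if $\Omega'$ is well partially ordered, so is the set of non-increasing maps $u:\N\to\Omega'$, ordered pointwise. Such a map is eventually constant, so it is given by a finite word $u_0\cdots u_a$ and a final value $u_\infty=u_a$. By Higman's lemma \cite{H}, any sequence of maps contains $u$ before $u'$ such that $u_\infty\leq u'_\infty$, and $u_i\leq u'_{h(i)}$ for $i\leq a$ and some strictly increasing $h$. As $h(i)\geq i$, we get $u_i\leq u'_i$ for $i\leq a$. For $i>a$ we have $u_i=u_\infty\leq u'_\infty\leq u'_i$. This proves the claim.

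By induction on $p$, the non-increasing maps $\N^p\to\Omega\cup\{\infty\}$ are well partially ordered. Attach to $\cC$ the map
$$\varphi_{\cC}(w)=\min\{\omega\mid(w',\omega)\in\cC\text{ for some }w'\leq w\},$$
where $\min\emptyset=\infty$. Then $\varphi_\cC\leq\varphi_{\cC'}$ implies $\cC\preceq\cC'$.
\end{proof}

\begin{theorem}\label{compare}
Let $v_k=v_{F_k}$ be a uniformly bounded sequence of functions arising from triples in $\cP$. After passing to a subsequence, $v_k(t)\leq v_{k+1}(t)$ for all $k$ and all $t\in[0,1]$.
\end{theorem}
\begin{proof}
We may assume that all $v_k\neq0$, and by Corollary \ref{length} that the intervals $J_k=J_{F_k}$ are non-decreasing. Choose an irrational $s\in J_1$. For every $k$, it lies in a chamber contained in $J_k$.

\emph{Step 1: a common family.} The pairs $(S_{k,s},D_{k,s})$ have coefficients in $\Lambda_s$ and bounded volume, so Theorem \ref{hmx}(3) applies. We stratify the base of the bounded family, resolve, make a finite \'etale base change, blow up strata, and pass to a subsequence. This gives a projective log smooth family $(\mathcal Z,\Sigma^1+\dots+\Sigma^q)$ over a smooth irreducible variety $T$, in which every non-empty intersection of the $\Sigma^i$ has irreducible fibers. Write $(Z_z,\Sigma_z)$ for the fiber over $z\in T$. For each $k$ there are a point $z_k$ and a birational map $Z_{z_k}\dashrightarrow S_{k,s}$, such that $\Sigma_{z_k}$ contains the exceptional divisors and the strict transform of the support of $D_{k,s}$.

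Let $\Gamma\subset Z_{z_k}$ be a prime divisor not in $\Sigma_{z_k}$. Then $\Gamma$ is a divisor on $S_{k,s}$, and $\alpha_s(\Gamma)=1$. Since $0<s<1$, this forces $m=1$ and $\beta=\gamma=0$ in Lemma \ref{support}. Hence
\begin{equation}\label{nopole}
\alpha_t(\Gamma)\geq1\quad\text{for all }t\in J_k.
\end{equation}

\emph{Step 2: spaces of sections.} Call $w\in\N^q\setminus\{0\}$ \emph{admissible} if the $\Sigma^i$ with $w_i>0$ have a common point. Such a $w$ defines a monomial valuation on every fiber. The divisors over $Z_z$ with log discrepancy $0$ for $(Z_z,\Sigma_z)$ correspond to the primitive admissible $w$; we call them \emph{monomial}. All other divisors over $Z_z$ have log discrepancy at least $1$. For a section $\sigma$ of a line bundle, let $w(\sigma)\geq0$ be the value of $w$ on a local equation of $\sigma$. Expanding that equation in local coordinates along the center of $w'$ shows that
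\begin{equation}\label{mono}
w\leq w'\ \Longrightarrow\ w(\sigma)\leq w'(\sigma)
\end{equation}
for admissible $w,w'$.

Let $\cC$ be a finite set of triples $(w,\beta,\gamma)$, with $w$ admissible, $\beta\in I_+$ and $\gamma\in\frac1r\N$. For rational $t\in(0,1)$, let $R_j(z,\cC,t)$ be the space of $\sigma\in H^0(Z_z,j(K_{Z_z}+\Sigma_z))$ such that
$$w(\sigma)\geq j\,\ell_{\beta,\gamma}(t)\quad\text{for all }(w,\beta,\gamma)\in\cC.$$
We claim that
$$g_\cC(t)=\lim_j\frac{(n-1)!}{j^{n-1}}\dim R_j(z,\cC,t),$$
taken over sufficiently divisible $j$, does not depend on $z$.

To see this, blow up strata of $\mathcal Z$ until every $w$ occurring in $\cC$ is a multiple $mw_0$, with $w_0$ a component of the reduced total boundary $\Sigma'$ of the new family $\mathcal Z'$. Lower the coefficient of each $w_0$ in $\Sigma'$ by the maximum of $0$ and the numbers $\ell_{\beta,\gamma}(t)/m$, for $(mw_0,\beta,\gamma)\in\cC$. These numbers are at most $1$, so the result is a boundary $\Psi$, log smooth over $T$. We have $R_j(z,\cC,t)=H^0(Z'_z,j(K_{Z'_z}+\Psi_z))$, and the claim follows from Theorem \ref{hmx}(4).

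By \eqref{mono}, the condition imposed by $(w,\beta,\gamma)$ implies the condition imposed by any larger triple. Thus
\begin{equation}\label{gmono}
\cC\preceq\cC'\ \Longrightarrow\ g_\cC(t)\leq g_{\cC'}(t)\quad\text{for all }t.
\end{equation}

\emph{Step 3: encoding $v_k$.} Fix $k$, and write $(Z,\Sigma)$ for the fiber over $z_k$. Consider each chamber $C\subset J_k$, and each monomial divisor $\Gamma$ which is a divisor on $S_t$ for $t\in C$. There are finitely many such pairs $(C,\Gamma)$. For each, form the triple $(mw_\Gamma,\beta,\gamma)$, where $w_\Gamma$ is the primitive vector of $\Gamma$ and $m,\beta,\gamma$ are given by Lemma \ref{support}. Let $\cC_k$ be the set of these triples. We claim that, for rational $t$ in any chamber of $J_k$ and sufficiently divisible $j$,
\begin{equation}\label{same}
R_j(z_k,\cC_k,t)=H^0(S_t,j(K_{S_t}+D_t)).
\end{equation}

Regard both sides as spaces of rational $j$-canonical forms, and put $\|\sigma\|_\Gamma=\ord_\Gamma(\sigma)+j$. A form $\sigma$ lies in the right side if and only if $\|\sigma\|_\Gamma\geq j\alpha_t(\Gamma)$ for all prime divisors $\Gamma$ on $S_t$. In that case the inequality holds for all $\Gamma$ over $S_t$. If instead $\sigma\in H^0(Z,j(K_Z+\Sigma))$, then $\|\sigma\|_\Gamma=w_\Gamma(\sigma)$ for monomial $\Gamma$, and $\|\sigma\|_\Gamma\geq j$ for all other $\Gamma$.

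Let $\sigma$ lie in the right side of \eqref{same}. Since $\alpha_t\geq0$, it has at most logarithmic poles along $\Sigma$. By \eqref{nopole}, it has no other poles on $Z$. For each triple of $\cC_k$, whichever chamber it comes from, Lemma \ref{support} gives
$$mw_\Gamma(\sigma)\geq jm\,\alpha_t(\Gamma)\geq j\,\ell_{\beta,\gamma}(t).$$
So $\sigma$ lies in the left side.

Conversely, let $\sigma$ lie in the left side, and let $\Gamma$ be a prime divisor on $S_t$. If $\Gamma$ is monomial, the triple coming from $\Gamma$ and the chamber of $t$ gives $\|\sigma\|_\Gamma\geq j\alpha_t(\Gamma)$. If not, then $\|\sigma\|_\Gamma\geq j\geq j\alpha_t(\Gamma)$, because $D_t$ is effective. This proves \eqref{same}, and so $g_{\cC_k}(t)=v_k(t)$.

\emph{Step 4.} Apply Lemma \ref{wqo} with $p=q+1$ and $\Omega=I_+$. After passing to a subsequence, $\cC_k\preceq\cC_{k+1}$ for all $k$. Since $J_k\subset J_{k+1}$, Step 3 and \eqref{gmono} give $v_k(t)\leq v_{k+1}(t)$ for all but finitely many rational $t\in J_k$. On the rest of $(0,1)$, $v_k$ vanishes. The theorem follows by continuity.
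\end{proof}

\section{The set of volumes}

By Theorem \ref{formula}, $V(X,B)$ is the finite sum of the positive numbers
$$c_F=nA_0(F)\int_0^1v_F(t)\,\frac{dt}{t^{n+1}},\qquad v_F\neq0.$$
Since $A_0(F)\geq1/r$, Corollary \ref{length} gives
\begin{equation}\label{cbound}
c_F\geq\frac\lambda r\,\max v_F.
\end{equation}

\begin{theorem}\label{dcc}
The set $\{V(X,B)\mid(X,B,\Delta)\in\cP(n,r,I)\}$ satisfies the DCC.
\end{theorem}
\begin{proof}
It is enough to show that the set of all $c_F$ satisfies the DCC. Suppose $c_{F_k}$ is strictly decreasing. By \eqref{cbound}, the functions $v_{F_k}$ are uniformly bounded. By Theorem \ref{compare}, we may assume that they are pointwise non-decreasing. The numbers $A_0(F_k)$ lie in $\frac1r\N$, so we may assume that they too are non-decreasing. Then $c_{F_k}$ is non-decreasing, which is a contradiction.
\end{proof}

The argument controls the whole function $u\mapsto V(X,B_u)$.

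\begin{theorem}\label{finite}
\begin{enumerate}
\item Every sequence in $\cP$ of bounded volume has a subsequence along which the functions $u\mapsto V(X,B_u)$ are pointwise non-decreasing.
\item For each $v$, the triples in $\cP$ with $V(X,B)=v$ give only finitely many different lists $\{(A_0(F),v_F)\mid v_F\neq0\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
The $c_F$ have a positive minimum. So in a sequence of bounded volume, the lists have bounded length, and we may assume the length is constant. Number the entries of each list. By \eqref{cbound} and Theorem \ref{compare}, we may assume that each entry $(A_0(F),v_F)$ is non-decreasing along the sequence. Theorem \ref{formula} then gives (1).

If the volume is constant, then each $c_F$ is constant along this subsequence. Since the $v_F$ are continuous and non-zero, each entry is constant. So there is no infinite sequence of distinct lists with the same volume.
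\end{proof}

The following corollary uses \cite[Theorem 1.1]{OA}. Applied to the identity map, that theorem says that an $n$-dimensional $\epsilon$-lc variety with $K_X$ $\Q$-Cartier has a klt $r$-complement near each point, with $r=r(n,\epsilon)$. The case $n=2$ is also contained in \cite{C}.

\begin{corollary}\label{eps}
Fix $n$, $I$, and $\epsilon>0$. Theorem \ref{dcc}, and Theorem \ref{bounded} below, hold for the pairs $(X,B)$ with $X$ $\epsilon$-lc of dimension $n$, $B$ having coefficients in $I$, and $(X,B)$ lc outside $x$.
\end{corollary}

\section{Pairs with a given volume}

We first transfer a bound on the Cartier index from the exceptional divisor to the lc modification, by the usual depth argument. In this section, $f:Y\to X$ is the lc modification of $(X,B)$, $E=E_Y$, and $L=K_Y+E+B_Y$.

\begin{proposition}\label{cartier}
Fix $n$, $I$ and $u>0$. There is $m$ with the following property. Let $(X,B)$ be an $n$-dimensional pair with coefficients in $I$, lc outside $x$, with $L^{n-1}\cdot E=u$. Suppose $Y$ has a klt boundary $\Xi$ such that $2L-(K_Y+\Xi)$ is $f$-ample. Then $mB$ is integral, and $mL$ is Cartier and $f$-free.
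\end{proposition}
\begin{proof}
The divisor $-P$ is effective and $\Q$-Cartier, with support $E$. For small rational $\delta>0$, the pair $(Y,B_Y+E+\delta P)$ is therefore lc, with no lc center contained in $E$. Let $j\geq0$ be such that $jL$ is integral. Then $E-jL$ is locally $\Q$-linearly equivalent to $E+\delta P$. By Theorem \ref{depth}, $\cO_Y(jL-E)$ has depth at least $\min(3,\codim y)$ at every point $y\in E$. Since $\cO_Y(jL)$ is $S_2$, the quotient
$$\mathcal Q_j=\cO_Y(jL)/\cO_Y(jL-E)$$
is an $S_2$ sheaf on $E$.

Taking $j=0$ shows that $E$ is $S_2$. It is also at worst nodal in codimension one \cite[2.31]{K}. So adjunction gives a projective semi-log canonical pair $(E,D)$, with $K_E+D=L|_E$ ample of volume $u$. Its coefficients lie in $\Lambda_1$. By Theorem \ref{hmx}(5), they lie in a finite set, and $K_E+D$ has bounded index.

Let $\Gamma$ be a prime divisor on the normalization of $E$ which is in case (2) of Proposition \ref{adj}. Write its coefficient as $1-(1-\beta)/m_\Gamma$. Either $\beta=1$, or $(1-\beta)/m_\Gamma$ lies in a finite set of positive numbers, and then $m_\Gamma$ is bounded. In both cases, $\beta$ lies in a finite set. The strict transform of each component of $B$ through $x$ meets $E$ in codimension two in $Y$, because $E$ supports a $\Q$-Cartier divisor. So each coefficient of $B$ is a summand of some $\beta$. Hence the coefficients of $B$ lie in a finite set.

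Next, $L$ has bounded index at each codimension two point of $Y$ lying on $E$. If the different has coefficient $1$ there, the point is an lc center, and Lemma \ref{index} applies. Otherwise $Y$ has a cyclic quotient singularity of bounded order $m_\Gamma$.

Choose a bounded even $m$ such that $mB$ is integral, $m(K_E+D)$ is Cartier, and $mL$ is Cartier at all these codimension two points. By the definition of the different, $\mathcal Q_m$ and $\cO_E(m(K_E+D))$ agree outside codimension two in $E$. Both are $S_2$, so $\mathcal Q_m$ is invertible.

Near a point $y\in E$, lift a generator of $\mathcal Q_m$ to a section of $\cO_Y(mL)$. Its divisor of zeros $G$ is effective and $\Q$-Cartier. Near $y$, the support of $G$ contains no point of $E$ of codimension at most one in $E$, since at such points $mL$ is Cartier and the section generates it. A $\Q$-Cartier divisor passing through $y$ would contain such a point. Hence $G=0$ near $y$, and $mL$ is Cartier there. Shrinking $X$, we may assume that $mL$ is Cartier everywhere. By Theorem \ref{bpf}, a bounded multiple of it is $f$-free.
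\end{proof}

\begin{theorem}\label{bounded}
For $v>0$ there is $m=m(n,r,I,v)$ such that every $(X,B,\Delta)\in\cP$ with $V(X,B)=v$ satisfies:
\begin{enumerate}
\item $m(K_X+B)$ is Cartier.
\item $\mathfrak a=f_*\cO_Y(mP)$ is an $\mathfrak m_x$-primary ideal of multiplicity $m^nv$, whose normalized blow-up is $Y$.
\item $X$ has multiplicity at most $m^nv$, and embedding dimension at most $m^nv+n-1$.
\end{enumerate}
Moreover, the exceptional pairs $(E,D)$ form a bounded family.
\end{theorem}
\begin{proof}
By Theorem \ref{finite}(2), there are finitely many possibilities for $L^{n-1}\cdot E=\sum_Fv_F(1)$. Write $K_Y+\Delta^Y=f^*(K_X+\Delta)$. For small rational $\delta>0$, the boundary $\Xi=(1-\delta)(E+B_Y)+\delta\Delta^Y$ is klt, and $K_Y+\Xi$ is $\Q$-linearly equivalent to $(1-\delta)L$ over $X$. So Proposition \ref{cartier} applies. Its proof also gives the last assertion.

Let $c\in(0,1)$ be the smallest lower endpoint of the intervals $J_F$. It is rational, and by Theorem \ref{finite}(2) it takes finitely many values. By Theorem \ref{formula}, $(X,B_t)$ is lc exactly for $t\leq c$. So $(X,B_c)$ is lc but not klt. It is klt outside $x$, so $x$ is an lc center. The coefficients of $B_c$ lie in a finite set, and Lemma \ref{index} bounds the index of $K_X+B_c$. Statement (1) now follows from
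$$c(K_X+B)=(K_X+B_c)-(1-c)(K_X+\Delta).$$

Thus, for a bounded $m$, the divisor $mP=mL-f^*(m(K_X+B))$ is Cartier, $f$-free and $f$-ample. So $\mathfrak a\cO_Y=\cO_Y(mP)$, and $\mathfrak a$ has multiplicity $-(mP)^n=m^nv$. This proves (2). The multiplicity of $\mathfrak m_x$ is at most that of $\mathfrak a$. Since $X$ is Cohen--Macaulay, Abhyankar's inequality \cite{A} bounds the embedding dimension by the multiplicity plus $n-1$.
\end{proof}

\begin{corollary}\label{gor}
Statements (2) and (3) hold, with $m=m(n,v)$, for isolated Gorenstein singularities of dimension $n$ and volume $v>0$.
\end{corollary}
\begin{proof}
As in \cite{Z}, $v=\sum a_i(L^{n-1}\cdot E_i)$ with positive integers $a_i$, and the numbers $L^{n-1}\cdot E_i$ lie in a DCC set. So $L^{n-1}\cdot E$ takes finitely many values. Proposition \ref{cartier} applies with $B=0$ and $\Xi=E+\delta P$. Since $K_X$ is Cartier, one concludes as above.
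\end{proof}

\section{Orbifold pairs and examples}

Call $(X,B)$ an \emph{orbifold pair} if $B=\sum(1-1/n_i)C_i$ with integers $n_i\geq1$, and $(X,B)$ is lc outside $x$. For surfaces, $V(X,B)$ is then the volume of the orbifold pair $(X,\sum(1/n_i)C_i)$ of \cite{W2}. Theorem \ref{dcc} with $r=1$ gives:

\begin{corollary}\label{orb}
In each dimension $n$, the volumes of orbifold pairs on Gorenstein canonical singularities satisfy the DCC. In particular, there is a least non-zero value $\nu_n$.
\end{corollary}

The germs in \cite{W2} are analytic, but this makes no difference. A rational double point is algebraic, and so is any log resolution of a curve on it. The branches may be replaced by algebraic ones meeting the exceptional divisor transversally at the same points, on an \'etale neighborhood of $x$. This does not change the decorated graph. So the next statement completes the proof of the DCC Volumes Conjecture.

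\begin{proposition}
$\nu_2=1/3528$.
\end{proposition}
\begin{proof}
Let $P=-\sum a_iE_i\neq0$ on the lc modification $Y$, and put $\chi_i=P\cdot E_i>0$. A sum of numbers $1-1/n_j$ which is at most $1$ is either of that same form or equal to $1$. By Proposition \ref{adj}, $\chi_i$ is therefore the degree of $K+D$ on a smooth curve, where all coefficients of $D$ are $1$ or of the form $1-1/k$. Hurwitz's bound gives $\chi_i\geq1/42$.

Let $Q=K_Y+E-f^*K_X=\sum A_iE_i$. The $A_i$ are at least $1$, and adjunction gives $Q\cdot E_i\geq-2$. Computing $P\cdot Q$ in two ways,
$$\frac1{42}\leq\sum A_i\chi_i=\sum a_i(-Q\cdot E_i)\leq2\sum a_i\leq84\sum a_i\chi_i=84\,V(X,B).$$
The value $1/3528$ is attained by \cite[Example 8.1]{W2}.
\end{proof}

There is a local form of Hurwitz's theorem on automorphisms.

\begin{corollary}
Let $(X,B)$ be a non-lc orbifold pair on a Gorenstein canonical germ. If a finite group $G$ acts faithfully on the germ, preserving $B$ and a generator of $\omega_X$, then $|G|\leq V(X,B)/\nu_n$.
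\end{corollary}
\begin{proof}
The action is free in codimension one. So the quotient $(X',B')$ is again an orbifold pair on a Gorenstein canonical germ. Its lc modification is $Y/G$, and its divisor $P'$ pulls back to $P$. Hence $V(X,B)=|G|\cdot V(X',B')$.
\end{proof}

The first two examples below are cones. Let $X$ be the cone over a polarized manifold $(Z,H)$, and $B$ the cone over a normal crossings boundary $D$ with $K_Z+D\sim_\Q aH$, $a>0$. The lc modification is the blow-up of the vertex with exceptional divisor $Z$, and $V(X,B)=a\,(K_Z+D)^{n-1}$.

\begin{example}\label{sylvester}
Let $s_0,s_1,s_2,\ldots=2,3,7,43,\ldots$ be Sylvester's sequence. Take $Z=\mathbb P^{n-1}$ and $H=\cO(n)$, so that $X$ is Gorenstein canonical. Let $D$ consist of $n+1$ general hyperplanes with coefficients $1-1/s_i$, $0\leq i\leq n$. Then $K_Z+D$ has degree $1/(s_{n+1}-1)$, and so
$$\nu_n\leq\frac1{n\,(s_{n+1}-1)^n}.$$
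For $n=2$ this is Wahl's example, and equality holds.
\end{example}

\begin{example}\label{sharp}
Take $Z=\mathbb P^{n-1}$, $H=\cO(e)$, and $2n+2$ general hyperplanes with coefficient $1/2$. Then $X$ is klt, and $V(X,B)=1/e$. Next take a smooth hypersurface $Z\subset\mathbb P^n$ of degree $n+1$, $H=\cO_Z(e)$, and a smooth quadric section with coefficient $1/2$. Then $X$ is Gorenstein and lc, and $V(X,B)=(n+1)/e$. In both families the volumes decrease to $0$. So in Theorem \ref{dcc} one can neither let $r$ vary nor allow the complement to be merely lc.
\end{example}

\begin{example}
Let $X=A_k$, and let $B$ be the reduced sum of two general hyperplane sections. The lc modification is the blow-up of the maximal ideal, with $P=-E$. Hence $V(X,B)=2$ for every $k$. So a fixed volume does not bound the topological type of $X$, although by Theorem \ref{bounded} it bounds the multiplicity and the embedding dimension.
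\end{example}

\end{document}
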